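\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}
\def\CC{{\mathbb C}}\def\EE{{\mathbb E}}\def\FF{{\mathbb F}}
\def\KK{{\mathbb K}}\def\NN{{\mathbb N}}\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}\def\ZZ{{\mathbb Z}}
\def\cO{{\mathcal O}}\def\cT{{\mathcal T}}
\def\eps{\varepsilon}
\def\llp{(\!(}\def\rrp{)\!)}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Transfer principles for operator bounds]
{Boundedness of integral operators on local fields: transfer principles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
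We prove transfer principles for inequalities that quantify over all measurable functions. Consider a positive integral operator, or a multilinear form, whose kernel comes from a constructible motivic function. We show that its regions of Lebesgue exponents over $\QQ_p$ and over $\FF_p\llp t\rrp$ become arbitrarily close as $p$ grows. For algebraic kernels the principle extends to the archimedean fields: the closed region over $\CC$ is exactly the intersection of the closed $p$-adic regions, and estimates over local function fields imply estimates over $\RR$. In characteristic zero we describe each closed region by orders of vanishing along arcs. The proofs rest on an entropy argument that replaces an arbitrary set by a polynomial image of a cube, of degree bounded independently of the field.
\end{abstract}

\maketitle

\section{Introduction}

The transfer principles of motivic integration compare one function, given by a formula, over different local fields. Its vanishing transfers by Cluckers and Loeser \cite{CL}. Its integrability, its boundedness and bounds for it transfer by Cluckers, Gordon and Halupczok \cite{CGH}, \cite{CGHb}. See \cite{Cl} for a recent survey.

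Most estimates of harmonic analysis are of another kind. They say that an operator is bounded, so they quantify over all test functions. Linear statements about all test functions can sometimes be reduced to definable ones, as in \cite{GH}, but a norm inequality is not linear. Moreover, subsets of $\QQ_p$ and of $\FF_p\llp t\rrp$ do not correspond to each other. For instance, nothing in $\QQ_p$ resembles the closed subfield $\FF_p\llp t^2\rrp$. We show that bounds for positive operators transfer nevertheless, up to an arbitrarily small change of the exponents. They even transfer between archimedean and non-archimedean fields.

Fix positive integers $n_1,\dots,n_m$ with sum $n$. For a local field $K$, write points of $K^n$ as $x=(x_1,\dots,x_m)$ with $x_j\in K^{n_j}$.

\begin{defn}\label{type}
Let $W:K^n\to[0,\infty]$ be a Borel function and let $c\in[0,1]^m$. Say that $W$ is \emph{of type $c$} if for each compact $Q\subset K^n$ there is a constant $C$ such that
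\[
\int_Q W(x)\prod_{j=1}^m f_j(x_j)^{c_j}\,dx\ \le\ C\prod_{j=1}^m\Big(\int_{K^{n_j}}f_j\Big)^{c_j}
\]
for all integrable $f_j\ge0$. The \emph{exponent region} of $W$ is
\[
\cT(W):=\{(s,c)\in[0,1]^{1+m}\mid W^s\text{ is of type }c\}.
\]
\end{defn}

Thus $W$ is of type $c$ when the form with kernel $W$ is locally bounded on $\prod_jL^{1/c_j}$. For $m=2$ this is an estimate between two Lebesgue spaces for an integral operator. For $c=0$ it is local integrability, the property studied in \cite{CGH}.

Here are our results in the simplest case. Let $g\in\ZZ[x]$ be nonzero and write $\cT_K$ for the exponent region of $|g|^{-1}$ over $K$.

\begin{quote}
\textbf{Transfer principle for operator bounds (basic form).}
The Hausdorff distance between $\cT_{\QQ_p}$ and $\cT_{\FF_p\llp t\rrp}$ tends to zero as $p\to\infty$. Moreover,
\[
\bigcap_p\overline{\cT_{\QQ_p}}\ =\ \overline{\cT_{\CC}}\ \subset\ \overline{\cT_{\RR}}.
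\]
\end{quote}

Theorem \ref{transfer} treats all constructible motivic kernels and all pairs of local fields with the same residue field. Theorem \ref{criterion} computes the closed region of an algebraic kernel over each local field of characteristic zero. Theorem \ref{arch} is the archimedean transfer principle.

For $c=0$, Theorem \ref{criterion} is the classical description of integrability by log discrepancies, or by arcs; see \cite{Ig}, \cite{ELM}. Over $\RR$, sharp exponents were obtained for level set operators in one-dimensional variables by Phong, Stein and Sturm \cite{PSS}, and for averages over curves by Tao and Wright \cite{TW} and Stovall \cite{St}. Gressman \cite{Gr} gave testing conditions in higher dimension on the critical scaling line. Christ \cite{Ch} raised the question whether sets of bounded algebraic complexity are almost extremal for Radon-like transforms. Our key Proposition \ref{key} is a statement of this kind. What matters for transfer is that its bound on the complexity is the same for all local fields.

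The proof of that proposition compares two measures of the size of a random point: its entropy, and a volume that algebraic equations and inequalities can detect. We reveal information about the point in stages, trading entropy against volume at an increasing rate. This expresses the entropy of the point, and bounds the entropies of all its projections, by one and the same average of volumes.

Several ingredients are borrowed. Comparing a counting dimension with an algebraic dimension at an optimal choice of parameters is the idea behind the Larsen--Pink inequality \cite{LP}, in the form given by Hrushovski and Wagner \cite{HW}. Letting the rate vary is modelled on Harder--Narasimhan filtrations. The use of entropy for such inequalities follows \cite{CC}, and the use of conditionally independent copies follows \cite{ZY}. Our volume is Temkin's K\"ahler seminorm \cite{Te} of $dx$.

The results have three limitations. They say nothing about endpoints, and we do not prove that the regions over $\QQ_p$ and $\FF_p\llp t\rrp$ are equal for a fixed large $p$. Kernels enter through their absolute values, so cancellation from additive characters is not used. Finally, as in \cite{CGH}, small positive characteristic is excluded.

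We work first over an abstract valued field in Section \ref{s:val}, then over a local field in Section \ref{s:loc}, and we let the field vary in Section \ref{s:tr}.

\subsection{Conventions}

A local field $K$ is $\RR$, $\CC$, or a non-archimedean local field. We write $|\cdot|$ for its module, so that $|z|=z\bar z$ on $\CC$. On tuples we use the maximum, and $U$ denotes the closed unit ball of $K$. Let $\varpi$ be a uniformizer, or $1/2$ if $K$ is archimedean, and put $q=|\varpi|^{-1}$.

For $\rho=q^{-\ell}$, a \emph{$\rho$-cell} of $K$ is a coset of $\varpi^\ell U$ if $K$ is non-archimedean, and a half-open dyadic interval or square of side $2^{-\ell}$ otherwise. A $\rho$-cell of $K^k$ is a product of such cells. Haar measure, also written $|\cdot|$, gives it measure $\rho^k$. We write $\pi_j(x)=x_j$, and we put $0^0=1$.

For a polynomial map $\psi$ from $n$-space to $k$-space over a field with an absolute value, $\|\psi\|$ is the largest absolute value of a coefficient. We let $J(\psi)$ be the largest value of $\|\Delta\|$, where $\Delta$ runs over the $k\times k$ minors of the Jacobian matrix $d\psi$.

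We use B\'ezout's theorem in the following form. If $\psi:K^k\to K^k$ has degree at most $D$, then each fibre has at most $D^k$ points where $\det d\psi\ne0$. In particular,
\begin{equation}\label{bezout}
\int_Z (f\circ\psi)\,|\det d\psi|\ \le\ D^k\int_{\psi(Z)}f
\end{equation}
for closed $Z\subset K^k$ and Borel $f\ge0$.

The region $\cT(W)$ is stable under decreasing any coordinate. Indeed, $W^{s'}\le1+W^s$ for $s'\le s$, the kernel $1$ is of every type, and $f^{c'}\le(1+f)^c$ for $c'\le c$.

\section{Volumes over a valued field}\label{s:val}

\subsection{The volume of a point}

In this section $\KK$ is a field with a non-archimedean absolute value, with value group $\RR_{>0}$ and residue characteristic zero. Fix an algebraically closed, spherically complete extension $\EE$ with the same value group, and let $\EE^\circ$ be its valuation ring. For an $\EE^\circ$-submodule $T$ of $(\EE^\circ)^n$, put
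\[
\vol T=\sup\{|\det(\xi_1,\dots,\xi_n)|:\ \xi_i\in T\}.
\]

\begin{defn}
For a subfield $B\subset\KK$ and $x\in\KK^n$ with $|x|\le1$, put
\[
T(x/B)=\{\xi\in\EE^n:\ |df(x)\,\xi|\le|f(x)|\text{ for all }f\in B[X]\}
\]
and $V(x/B)=\log\vol T(x/B)\in[-\infty,0]$.
\end{defn}

In the next three statements, $B$ and $x$ are as in this definition.

\begin{prop}[Volume formula]\label{formula}
One has
\[
V(x/B)=\inf_u\ \log\frac{|u_1(x)\cdots u_n(x)|}{|\det du(x)|},
\]
where $u$ runs over the tuples in $B[X]^n$ with $\det du(x)\ne0$.
\end{prop}

\begin{prop}[Images]\label{images}
Let $\psi$ be a polynomial map over $B$ with $|\psi(x)|\le1$. Then
\[
d\psi(x)\,T(x/B)=T(\psi(x)/B).
\]
If $\pi$ is a coordinate projection, then $V(\pi x/B)\ge V(x/B)$. If moreover $B\subset B'\subset\KK$ and $V(x/B')>-\infty$, then
\begin{equation}\label{drop}
V(x/B)-V(x/B')\ \ge\ V(\pi x/B)-V(\pi x/B').
\end{equation}
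\end{prop}

\begin{prop}[Realization]\label{realize}
Suppose that $V(x/B)>-\infty$. Let $g_1,\dots,g_d\in B[X]$ be nonzero and let $\eta>0$. Then there is a polynomial map $\varphi:\KK^n\to\KK^n$ such that
\begin{enumerate}
\item $\varphi(0)=x$, $\|\varphi-x\|<1$, and $\|g_i\circ\varphi-g_i(x)\|<|g_i(x)|$ for all $i$;
\item $\log J(\varphi)\ge V(x/B)-2n\eta$;
\item $\log J(\pi\circ\varphi)\le V(\pi x/B)$ for every coordinate projection $\pi$.
\end{enumerate}
\end{prop}

\subsection{Proofs}

Call a derivation $\partial$ from a subfield $F\subset\EE$ to $\EE$ \emph{contractive} if $|\partial f|\le|f|$ for all $f\in F$. The following lemma is of a standard kind; compare \cite[Chapter 6]{ADH}.

\begin{lem}\label{extend}
Every contractive derivation $F\to\EE$ extends to a contractive derivation of $\EE$.
\end{lem}

\begin{proof}
By Zorn's lemma we may assume that $\partial$ has no proper contractive extension. Then $F$ is complete, since $\partial$ extends by continuity.

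Suppose that $F$ has a proper finite extension. As the residue characteristic is zero, this extension is tame. So there is $a\in\EE$ of degree $e>1$ over $F$ such that $|\sum_{i<e}f_ia^i|=\max_i|f_ia^i|$ for all $f_i\in F$, and such that one of the following holds:
\begin{itemize}
\item $a^e\in F$;
\item $|a|=1$, and the minimal polynomial $P$ of $a$ has integral coefficients and satisfies $|P'(a)|=1$.
\end{itemize}
In both cases, differentiating the equation of $a$ shows that the unique extension of $\partial$ to $F(a)$ satisfies $|\partial a|\le|a|$. It is therefore contractive, a contradiction. Hence $F$ is algebraically closed.

Suppose that there is $y\in\EE\setminus F$. The balls $\{z:|z-\partial a|\le|y-a|\}$, for $a\in F$, meet pairwise, because $|\partial a-\partial a'|\le|a-a'|$. So they have a common point, which we take as $\partial y$. The group $F(y)^\times$ is generated by $F^\times$ and the elements $y-a$, so this extension is contractive. Hence $F=\EE$.
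\end{proof}

\begin{proof}[Proof of Proposition \ref{images}]
The map $\partial\mapsto\partial x$ identifies the contractive derivations $B(x)\to\EE$ that vanish on $B$ with $T(x/B)$. Under this identification, $d\psi(x)$ is restriction to $B(\psi(x))$. It is surjective by Lemma \ref{extend}.

For a coordinate projection $\pi$ and any submodule $T\subset(\EE^\circ)^n$ one has
\[
\vol T=\vol(\pi T)\cdot\vol(T\cap\ker\pi).
\]
For finitely generated $T$ this follows by bringing a system of generators into triangular form. The general case follows by taking suprema. The last factor is at most $1$, and for $T=T(x/B)$ it can only decrease when $B$ grows. This gives the two inequalities.
\end{proof}

\begin{proof}[Proof of Propositions \ref{formula} and \ref{realize}]
For $\xi_1,\dots,\xi_n\in T(x/B)$, the entries in the $i$-th row of $du(x)\cdot(\xi_1,\dots,\xi_n)$ are bounded by $|u_i(x)|$. So $V(x/B)$ is at most the infimum.

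If a nonzero polynomial over $B$ vanishes at $x$, take one of least degree as $u_1$. Then $du_1(x)\neq0$, and completing $u_1$ by coordinate functions shows that the infimum is $-\infty$. When the infimum is $-\infty$ there is nothing more to prove. So assume that it is finite. Then $x$ is algebraically independent over $B$, and we identify polynomials with their values at $x$.

Choose $u$ attaining the infimum up to $\eta$. Let $\partial_i=\partial/\partial u_i$; these are commuting derivations of $F=B(x)$. Replacing $u_i$ by a nonzero $f\in B[x]$ multiplies $\det du/(u_1\cdots u_n)$ by $u_i\partial_if/f$. The choice of $u$ therefore gives
\begin{equation}\label{almost}
|u_i\,\partial_if|\le e^{\eta}|f|
\end{equation}
for all $f\in B[x]$, and hence for all $f\in F$.

Take $\theta\in\KK$ with $|\theta|=e^{-2\eta}$ and put $\xi_i=\theta u_i\,\partial_ix$. Then $\xi_i\in T(x/B)$, and
\begin{equation}\label{detxi}
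|\det(\xi_1,\dots,\xi_n)|=e^{-2n\eta}\,\frac{|u_1\cdots u_n|}{|\det du|}.
\end{equation}
Since $\eta$ is arbitrary, Proposition \ref{formula} follows.

Now consider the Taylor homomorphism of $B$-algebras
\[
\sigma:F\to\KK[[h_1,\dots,h_n]],\qquad
\sigma(f)=\sum_\alpha\frac{\partial^\alpha f}{\alpha!}\,(\theta u)^\alpha h^\alpha.
\]
By \eqref{almost} and $|\alpha!|=1$, the coefficient of $h^\alpha$ has absolute value at most $e^{-\eta|\alpha|}|f|$. In particular $\|\sigma(f)\|=|f|$.

The tuple of power series $\Phi=\sigma(x)$ satisfies (1), because $g_i\circ\Phi=\sigma(g_i(x))$. Further, $\partial\Phi/\partial h_i=\theta u_i\,\sigma(\partial_ix)$. Hence the norm of any minor of $d\Phi$ equals the absolute value of the corresponding minor of $(\xi_1,\dots,\xi_n)$. So $\Phi$ satisfies (2) by \eqref{detxi}, and (3) by Proposition \ref{images}.

The coefficients of $\Phi$ are bounded by $1$ and tend to zero. The numbers $J(\Phi)$, $|g_i(x)|$ and $\vol T(\pi x/B)$ are positive. Therefore a sufficiently long truncation $\varphi$ of $\Phi$ still satisfies (1)--(3).
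\end{proof}

\section{Bounds over a fixed local field}\label{s:loc}

\subsection{Testing on boxes}

Let $K$ be a local field. Let $g=(g_1,\dots,g_d)$ be a tuple of nonzero polynomials on $K^n$ of degree at most $d$. Say that $x'$ is \emph{$g$-close} to $x$ if
\[
g_i(x)\ne0\quad\text{and}\quad|g_i(x')-g_i(x)|\le\tfrac14|g_i(x)|\qquad\text{for all }i.
\]

\begin{defn}
A kernel $W$ is \emph{controlled by $g$} if there is a constant $C$ such that $C^{-1}W(x)\le W(x')\le CW(x)<\infty$ whenever $x'$ is $g$-close to $x$.

A \emph{box} is a polynomial map $\varphi:K^n\to K^n$ with $J(\varphi)\ne0$. We write $\varphi_j=\pi_j\circ\varphi$; note that $J(\varphi_j)\ne0$. The box is \emph{adapted to $g$} if $\varphi(h)$ is $g$-close to $\varphi(0)$ for all $h\in U^n$.

Say that $W$ \emph{passes the test $(c,D)$} if, for every $A$, the quantity
\begin{equation}\label{test}
W(\varphi(0))\,J(\varphi)\prod_jJ(\varphi_j)^{-c_j}
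\end{equation}
is bounded on the set of adapted boxes of degree at most $D$ with $\|\varphi\|\le A$.
\end{defn}

\begin{thm}[Testing]\label{testing}
Let $0<\eps<1$, let $W$ be controlled by $g$, and let $c\in[0,1]^m$.
\begin{enumerate}
\item For each $D$ there is $M=M(n,D,\eps)$ with the following property. If $K$ has characteristic zero or larger than $M$, and $W$ is of type $c$, then $W$ passes the test $((1-\eps)c,D)$.
\item There is $D=D(n,d,\eps)$ with the following property. If $K$ has characteristic zero or larger than $D$, and $W$ passes the test $(c,D)$, then $W^{1-\eps}$ is of type $(1-\eps)c$.
\end{enumerate}
\end{thm}

The two parts rest on the two propositions below. The second is the main technical result of the paper.

\begin{prop}\label{size}
Given $n$, $D$ and $0<\eps<1$, there is $M$ such that the following holds for every local field $K$ and every $A\ge q$ with $|M!|\ge A^{-1}$. If $\psi:K^n\to K^k$ has degree at most $D$, with $\|\psi\|\le A$ and $J(\psi)\neq0$, then
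\[
|\psi(U^n)|\le A^MJ(\psi)^{1-\eps}.
\]
\end{prop}

\begin{prop}\label{key}
Given $n$, $d$ and $\eps>0$, there is $D\ge1$ such that the following holds for every local field $K$, every $A\ge q$ with $|D!|\ge A^{-1}$, every $g$ as above and every $c\in[0,1]^m$. Let $\rho=q^{-\ell}\le A^{-D}$, and let $\Omega\subset\{|x|\le A\}$ be a nonempty union of $\rho$-cells. Then there is a box $\varphi$ of degree at most $D$, adapted to $g$, with $\|\varphi\|\le A$ and $\varphi(0)\in\Omega$, such that
\begin{equation}\label{keyineq}
\frac{J(\varphi)}{\prod_jJ(\varphi_j)^{c_j}}\ \ge\ \rho^{\eps}\,\frac{|\Omega|}{\prod_j|\pi_j\Omega|^{c_j}}.
\end{equation}
\end{prop}

\subsection{Preliminaries for the proofs}\label{prelim}

We prove both propositions by passing to a limit of counterexamples. Suppose that we are given local fields $K_\nu$ and positive numbers $A_\nu,N_\nu$, for $\nu\ge1$, with
\begin{equation}\label{asym}
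A_\nu\ge q_\nu,\qquad|\nu!|\ge A_\nu^{-1},\qquad(\log A_\nu)/N_\nu\to0.
\end{equation}
All limits below are taken along a fixed non-principal ultrafilter.

For $a=(a_\nu)\in\prod K_\nu$ put $|a|=\lim|a_\nu|^{1/N_\nu}$. Let $\KK$ be the ring $\{|a|<\infty\}$ modulo the ideal $\{|a|=0\}$. For $K_\nu=\RR$ this is Robinson's asymptotic field \cite{LR}. Since $N_\nu\to\infty$, the absolute value of the field $\KK$ is non-archimedean. By \eqref{asym}, its value group is $\RR_{>0}$ and all nonzero integers have absolute value $1$. So Section \ref{s:val} applies to $\KK$.

Suppose that we are also given a probability space for each $\nu$. Their ultraproduct carries the Loeb measure \cite{Lo}. This is a countably additive probability measure for which an ultraproduct of events has the limit of their probabilities. For uniformly integrable real random variables, expectation commutes with the limit.

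Let $y_\nu\in K_\nu^k$ and $b_\nu\in K_\nu^e$ be random vectors bounded by a fixed power of $A_\nu$, where $b_\nu$ takes finitely many values. At each sample point of the ultraproduct they define $y\in\KK^k$ and $b\in\KK^e$, with $|y|\le1$. We abbreviate
\[
V(y/b)=V(y/\QQ(b)).
\]
In Proposition \ref{formula} we may clear denominators and take $u$ over $\ZZ[b]$. Hence $V(y/b)$ is a Borel function of the countably many random variables $|P(y,b)|$, with $P$ a polynomial over $\ZZ$. In particular it is measurable, and its law depends only on the laws of the pairs $(y_\nu,b_\nu)$.

\begin{lem}\label{density}
Suppose that $y_\nu$ has a conditional density given $b_\nu$. Write the value of this density at $(y_\nu,b_\nu)$ as $e^{-N_\nu\iota_\nu}$. Then $\lim\iota_\nu\le V(y/b)$ almost surely.
\end{lem}

\begin{proof}
Let $a<a'$ be rational numbers. We show that the event where $V(y/b)<a$ and $\lim\iota_\nu>a'$ is null.

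If $V(y/b)<a$, Proposition \ref{formula} gives polynomials $u_i(Y,b)$ over $\ZZ$ and rational numbers $\alpha,\alpha_1,\dots,\alpha_k$ with $\sum\alpha_i-\alpha<a$ such that, for most $\nu$, the point $y_\nu$ lies in
\[
Z_\nu(b_\nu)=\{Y:\ |u_i(Y,b_\nu)|\le e^{\alpha_iN_\nu}\text{ for all }i,\ \ |\det d_Yu(Y,b_\nu)|\ge e^{\alpha N_\nu}\}.
\]
There are countably many choices of these data, so we may fix one. By \eqref{bezout}, $|Z_\nu(b_\nu)|\le Ce^{aN_\nu}$, where $C$ depends only on $u$. Hence the probability that $y_\nu\in Z_\nu(b_\nu)$ and $\iota_\nu>a'$ is at most $Ce^{(a-a')N_\nu}$. This tends to zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{size}]
Suppose that for each $\nu$ there is a counterexample $(K_\nu,A_\nu,\psi_\nu)$ with $M=\nu$. We may assume that $k$ is constant. Put $N_\nu=-\log J(\psi_\nu)$. Since $|\psi_\nu(U^n)|\le(CA_\nu)^k$ with $C=C(n,D)$, we have $N_\nu\ge(\nu-O(1))\log A_\nu$ for large $\nu$. So \eqref{asym} holds.

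Let $y_\nu$ be uniformly distributed on $\psi_\nu(U^n)$, and let $b_\nu$ be the constant vector of coefficients of $\psi_\nu$. Lemma \ref{density} gives $V(y/b)\ge-(1-\eps)$ almost surely.

On the other hand, the limit map $\psi$ over $\KK$ has $J(\psi)=e^{-1}$. At every sample point, $y=\psi(h)$ for some $h\in\KK^n$ with $|h|\le1$. By Proposition \ref{images}, $T(y/\QQ(b))\subset d\psi(h)(\EE^\circ)^n$. The Cauchy--Binet formula gives $V(y/b)\le-1$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

Suppose that for each $\nu$ there is a counterexample $(K_\nu,A_\nu,g_\nu,c_\nu,\rho_\nu,\Omega_\nu)$ with $D=\nu$. We may assume that the $n_j$ are constant and that each polynomial in $g_\nu$ has norm $1$. Put $N_\nu=-\log\rho_\nu$ and $c=\lim c_\nu$. Then \eqref{asym} holds, and we use Section \ref{prelim}. We mostly omit the index $\nu$.

\medskip
\emph{Step 1: entropy and volume.}
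Let $x$ be uniformly distributed on $\Omega$. Let $z$ be the $\rho$-cell of $x$, and $z_j$ that of $x_j$. Enlarge the probability spaces by a sequence of independent auxiliary variables, uniform on $[0,1]$.

An \emph{observation} is a sequence $b$ of finitely valued random vectors $b_\nu\in K_\nu^e$ with $|b_\nu|\le A_\nu$, where $b_\nu$ is a function of $z$ and of the first $e'$ auxiliary variables. Here $e$ and $e'$ do not depend on $\nu$. An observation $b'$ \emph{refines} $b$ if $b$ is an initial segment of $b'$. The position of $x$ within its cell is independent of $z$ and of all observations.

With $\Ent$ for Shannon entropy and $\mathbf E$ for expectation, put
\begin{align*}
\delta(b)&=\lim\frac{\Ent(z\mid b)}{N}-n,&v(b)&=\mathbf E\,V(x/b),\\
\delta_j(b)&=\lim\frac{\Ent(z_j\mid b)}{N}-n_j,&v_j(b)&=\mathbf E\,V(x_j/b).
\end{align*}

The conditional density of $x$ given $b$ is $\rho^{-n}$ times the conditional probability of its cell. So the variables $\iota_\nu$ of Lemma \ref{density} satisfy $\iota_\nu\ge-n$ and $\lim\mathbf E\,\iota_\nu=\delta(b)$. They are uniformly integrable, since $\iota_\nu>a$ has probability at most $|\Omega|e^{-aN}$. The lemma shows that $-n\le V(x/b)\le0$ almost surely, and that
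\begin{equation}\label{dv}
-n\le\delta(b)\le v(b)\le0.
\end{equation}
By Proposition \ref{images}, the $v_j(b)$ lie in $[-n,0]$ as well.

\medskip
\emph{Step 2: copying information about one projection.}
Let $b'$ refine $b$, and fix $j$. We claim that there is a refinement $\tilde b$ of $b$ with
\begin{equation}\label{copy}
\delta(b)-\delta(\tilde b)=\delta_j(b)-\delta_j(b'),\qquad
v(b)-v(\tilde b)\ge v_j(b)-v_j(b').
\end{equation}
Use a new auxiliary variable to draw $\tilde b$ from the conditional law of $b'$ given $(z_j,b)$. Then $\tilde b$ is an observation refining $b$, and $(x_j,\tilde b)$ has the same law as $(x_j,b')$. Moreover, $\tilde b$ and $z$ are conditionally independent given $(z_j,b)$. So the conditional mutual informations satisfy
\[
I(z;\tilde b\mid b)=I(z_j;\tilde b\mid b)=I(z_j;b'\mid b).
\]
This is the equality in \eqref{copy}. Taking expectations in \eqref{drop} gives $v(b)-v(\tilde b)\ge v_j(b)-v_j(\tilde b)$. Since $v_j(\tilde b)=v_j(b')$, the claim follows.

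\medskip
\emph{Step 3: a chain of observations.}
Fix an integer $L\ge2$ and then $\eta>0$ such that
\[
n/L+(m+1)L\eta+2n\eta<\eps.
\]
Let $b_0$ be the constant observation that lists the coefficients of $g$. For $1\le i<L$, choose a refinement $b_i$ of $b_{i-1}$ at which
\[
\delta(b)-\tfrac iL\,v(b)
\]
is within $\eta$ of its supremum over all refinements $b$ of $b_{i-1}$. This supremum is finite by \eqref{dv}. Finally, fix a point in each cell, and obtain $b_L$ from $b_{L-1}$ by appending the chosen point of $z$. Write $\delta^i$, $v^i$, $\delta_j^i$, $v_j^i$ for the values at $b_i$.

Comparing $b_i$ with $b_{i-1}$ itself gives
\[
\delta^{i-1}-\delta^i\le\tfrac iL(v^{i-1}-v^i)+\eta\qquad(1\le i<L).
\]
Add these inequalities to $\delta^{L-1}\le v^{L-1}$. Using $v^0-v^L\le n$, we find
\begin{equation}\label{upper}
\delta^0\ \le\ \frac1L\sum_{i=0}^{L-1}v^i+L\eta\ \le\ \frac1L\sum_{i=1}^{L}v^i+\frac nL+L\eta.
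\end{equation}

Next, apply Step 2 to $b=b_i$ and $b'=b_{i+1}$, and compare $b_i$ with $\tilde b$. This gives
\[
\delta_j^i-\delta_j^{i+1}\ge\tfrac iL(v_j^i-v_j^{i+1})-\eta\qquad(1\le i<L).
\]
The same inequality holds for $i=0$, because conditioning does not increase entropy. At the end of the chain, $\delta_j^L=-n_j$. Also $v_j^L\le-n_j$, because in $\KK$ each coordinate of $x$ lies within $e^{-1}$ of an entry of $b_L$. Adding the inequalities above to $\delta_j^L\ge v_j^L$, we find
\begin{equation}\label{lower}
\delta_j^0\ \ge\ \frac1L\sum_{i=1}^{L}v_j^i-L\eta.
\end{equation}

\medskip
\emph{Step 4: the box.}
The cell $z$ is uniformly distributed, and $z_j$ takes $\rho^{-n_j}|\pi_j\Omega|$ values. Hence
\[
\delta^0-\sum_jc_j\delta_j^0\ \ge\ \beta:=\lim\frac1N\log\frac{|\Omega|}{\prod_j|\pi_j\Omega|^{c_j}}.
\]
By \eqref{upper} and \eqref{lower}, there are an index $i$ and a sample point at which $V(x/b_i)$ is finite and
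\[
V(x/b_i)-\sum_jc_jV(x_j/b_i)\ \ge\ \beta-n/L-(m+1)L\eta.
\]
The limit of $g$ consists of nonzero polynomials over $B=\QQ(b_i)$. Proposition \ref{realize} now gives a polynomial map $\varphi$ over $\KK$ with
\[
\log J(\varphi)-\sum_jc_j\log J(\varphi_j)>\beta-\eps.
\]
All terms here are finite, since $J(\varphi)\neq0$.

Lift the coefficients of $\varphi$ to obtain maps $\varphi_\nu$ of bounded degree, with $\varphi_\nu(0)=x_\nu\in\Omega_\nu$. For most $\nu$, the map $\varphi_\nu$ is a box of degree at most $\nu$ and satisfies \eqref{keyineq}. The inequalities in Proposition \ref{realize}(1) are strict, so for most $\nu$ they hold with a factor exponentially small in $N_\nu$. Thus $\varphi_\nu$ is adapted to $g_\nu$ and $\|\varphi_\nu\|\le A_\nu$. This contradicts the choice of the counterexamples. \qed

\subsection{Proof of Theorem \ref{testing}}

In this proof, constants $C$ may depend on $K$, $W$, $g$, $D$ and on the bounded sets considered.

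\medskip
(1) Take $M$ from Proposition \ref{size}. Let $\varphi$ be an adapted box of degree at most $D$ with $\|\varphi\|\le A$. We may enlarge $A$ so that the proposition applies. By compactness and homogeneity, $\|P\|\le C\int_{U^n}|P|$ for polynomials $P$ of bounded degree. Using \eqref{bezout}, then Definition \ref{type} for the characteristic functions of the sets $\varphi_j(U^n)$, and then Proposition \ref{size}, we get
\[
W(\varphi(0))J(\varphi)\le C\int_{\varphi(U^n)}W\le C\prod_j|\varphi_j(U^n)|^{c_j}\le C\prod_jJ(\varphi_j)^{(1-\eps)c_j}.
\]

\medskip
(2) Put $G=g_1\cdots g_d$ and $\kappa=2^{-n}d^{-2}$. For bounded $Q$ and $0<r\le1$ one has
\begin{equation}\label{sublevel}
|\{x\in Q:|G(x)|\le r\}|\le Cr^\kappa.
\end{equation}
This follows by induction on $n$: either the leading coefficient of $G$ in the last variable is at most $r^{1/2}$, or the last variable lies within $r^{1/(2d^2)}$ of a root. Put $\eta=\kappa\eps/2$, and take $D$ from Proposition \ref{key} with $\eta$ in place of $\eps$.

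Let $Q$ be a product of finite unions of $1$-cells of $K$. Choose $A\ge q$ with $Q\subset\{|x|\le A\}$ and $|D!|\ge A^{-1}$, and choose $\ell_0$ with $q^{-\ell_0}\le A^{-D}$. For a large constant $C_1$ and for $\ell\ge\ell_0$, let $Q_\ell$ be the union of those $q^{-\ell}$-cells in $Q$ that contain a point $x$ with
\[
C_1q^{-\ell}<|G(x)|\le C_1q^{1-\ell}.
\]
If $C_1$ is large enough, the $Q_\ell$ cover $Q\setminus\{G=0\}$, and every point within $2q^{-\ell}$ of such a point $x$ is $g$-close to it.

Fix $\ell$ and put $\rho=q^{-\ell}$. Then $|Q_\ell|\le C\rho^\kappa$ by \eqref{sublevel}. On $Q_\ell$, the kernel $W$ agrees up to a factor $C$ with a function $W'$ that is constant on $\rho$-cells. Testing on the adapted boxes $h\mapsto x+\varpi^\ell h$ shows that $W'\le C\rho^{-n}$.

We claim that, whenever $\int f_j=1$ for all $j$,
\begin{equation}\label{onescale}
\int_{Q_\ell}W'\prod_jf_j^{c_j}\le C\ell^{m+1}\rho^{-\eta}.
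\end{equation}
By Jensen's inequality we may replace each $f_j$ by its averages on $\rho$-cells. We then replace it by $\max(f_j,1)$ on $\pi_jQ$, so that $1\le f_j\le\rho^{-n}$ there and $\int f_j\le C$. The cells with $W'\le\rho^{nm}$ contribute at most $C$.

The other cells fall into at most $C\ell^{m+1}$ sets $\Omega$, on each of which $W'$ and the $f_j$ lie within a factor $2$ of constants $\lambda$ and $\lambda_j$. For such a set, $|\pi_j\Omega|\le C/\lambda_j$. Apply the test to the box given by Proposition \ref{key}. Since $\varphi(0)\in\Omega$, this yields
\[
\lambda\,|\Omega|\le C\rho^{-\eta}\prod_j|\pi_j\Omega|^{c_j}\le C\rho^{-\eta}\prod_j\lambda_j^{-c_j}.
\]
Summing over the sets $\Omega$ proves \eqref{onescale}.

By H\"older's inequality,
\[
\int_{Q_\ell}\Big(W\prod_jf_j^{c_j}\Big)^{1-\eps}\le|Q_\ell|^\eps\big(C\ell^{m+1}\rho^{-\eta}\big)^{1-\eps}\le C\ell^{m+1}q^{-\eta\ell}.
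\]
The right-hand side is summable over $\ell$, so $W^{1-\eps}$ is of type $(1-\eps)c$. \qed

\section{Transfer principles for operator bounds}\label{s:tr}

\subsection{The motivic setting}

Let $\cO$ be the ring of integers of a number field. We use constructible motivic functions in the Denef--Pas language with coefficients in $\cO[[t]]$, as in \cite[Section 4.2]{CGH}. Consider non-archimedean local fields $K$ over $\cO$, with a chosen uniformizer and with large residue characteristic. A constructible motivic function $F$ on affine $n$-space gives a function $F_K:K^n\to\QQ$ for each of them. It is a finite sum of products of functions of four kinds:
\begin{itemize}
\item definable $\ZZ$-valued functions $\alpha$;
\item the functions $q^{\alpha}$;
\item the constants $1/(1-q^{-i})$, for $i\ge1$;
\item the cardinalities of definable families of subsets of a power of the residue field.
\end{itemize}
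Residue fields are regarded as $\cO$-algebras. We need two known results.

First, by Pas's elimination of valued field quantifiers \cite{Pas}, there are nonzero polynomials $g_1,\dots,g_d$ over $\cO[[t]]$ such that $F_K(x)$ depends only on the valuations and the angular components of the $g_i(x)$, as soon as the residue characteristic is large.

Second, by \cite[Theorem 4.4.2]{CGH}, for each such $F$ there is $M$ such that, in residue characteristic larger than $M$, whether $F_K$ is locally bounded on $K^n$ depends only on the residue field of $K$.

\begin{thm}[Transfer principle for operator bounds]\label{transfer}
Let $F$ be a constructible motivic function on affine $n$-space and let $\eps>0$. There is $M$ such that the following holds for all $K$ and $K'$ with isomorphic residue fields of characteristic larger than $M$. The regions $\cT(|F_K|)$ and $\cT(|F_{K'}|)$ are at Hausdorff distance at most $\eps$ for the maximum norm.
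\end{thm}

Here $|F_K|$ is the real absolute value. Since the regions are stable under decreasing coordinates, every estimate over $K$ holds over $K'$ once each exponent is lowered by $\eps$, or to zero.

\subsection{Algebraic kernels and the archimedean fields}

An \emph{algebraic kernel} is a function
\[
W_K(x)=\prod_{l}|a_l(x)|^{e_l},
\]
where the product is finite, the $e_l$ are real numbers, and each $a_l$ is a nonempty tuple of nonzero polynomials. It is controlled by the tuple $g$ of all these polynomials. Its values where one of them vanishes play no role.

Let $k$ be a field containing the coefficients. An \emph{arc of boxes over $k$} is a tuple $\varphi\in k[\tau,h_1,\dots,h_n]^n$ with $\det d_h\varphi\ne0$. For a tuple of polynomials, write $\ord$ for the least order in $\tau$ of an entry. Let $\Delta_j(\varphi)$ be the tuple of the $n_j\times n_j$ minors of $d_h\varphi_j$, and define
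\[
\lambda_\varphi(s,c)=\ord\det d_h\varphi+s\sum_le_l\ord(a_l\circ\varphi)-\sum_jc_j\ord\Delta_j(\varphi).
\]
Let $\cT^{\rm arc}_k$ be the set of $(s,c)\in[0,1]^{1+m}$ such that $\lambda_\varphi(s,c)\ge0$ for every arc of boxes over $k$. This set does not involve any topology on $k$.

\begin{thm}[Algebraic criterion]\label{criterion}
Let $K$ be any local field of characteristic zero, and let $W_K$ be an algebraic kernel with coefficients in $K$. Then
\[
\overline{\cT(W_K)}=\cT_K^{\rm arc}.
\]
\end{thm}

\begin{thm}[Archimedean transfer principle]\label{arch}
Let $W$ be an algebraic kernel with coefficients in $\ZZ$, and put $\cT=\overline{\cT(W_\CC)}$.
\begin{enumerate}
\item One has $\cT\subset\overline{\cT(W_K)}$ for every local field $K$ of characteristic zero.
\item For every integer $M$ and every prime $p_0$,
\[
\cT=\bigcap_{p>M}\overline{\cT(W_{\QQ_p})}=\bigcap_{[K:\QQ_{p_0}]<\infty}\overline{\cT(W_K)}.
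\]
\item For every $0<\eps<1$, one has $(1-\eps)\cT\subset\cT(W_K)$ for all local fields $K$ of sufficiently large positive characteristic.
\item A point that lies in $\overline{\cT(W_{\FF_p\llp t\rrp})}$ for all large $p$ lies in $\cT$, and hence in $\overline{\cT(W_\RR)}$.
\end{enumerate}
\end{thm}

\begin{remark}
By Theorem \ref{criterion}, the closed exponent region of a complex algebraic kernel is unchanged when an arbitrary automorphism of $\CC$ is applied to its coefficients.
\end{remark}

\begin{remark}
Averages over subvarieties enter in their discretized form. Let $P_j:K^{n_1}\to K^{n_j}$ be polynomial maps for $2\le j\le m$. Put $n'=n-n_1$ and
\[
W=\max_{j\ge2}|x_j-P_j(x_1)|^{-n'},
\]
where the power is applied to the maximum. Near its singular set, the form with kernel $W^{1-\eps}$ is comparable to
\[
\sum_{\ell\ge0}q^{-\eps n'\ell}\int f_1(x_1)\prod_{j\ge2}(\mathrm{Av}_\ell f_j)(P_j(x_1))\,dx_1,
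\]
where $\mathrm{Av}_\ell$ averages over balls of radius $q^{-\ell}$. So the theorems apply to polynomial Radon-like transforms and nonlinear Brascamp--Lieb forms at a finite resolution, with the loss of a small power of that resolution.
\end{remark}

\subsection{Proofs of the transfer principles}

\begin{proof}[Proof of Theorem \ref{transfer}]
Choose an integer $L\ge2$ with $3/L\le\eps$, and put $\eta=1/L$. Let $g$ be given by Pas's theorem. After repeating entries, we may assume that its $d$ entries have degree at most $d$. In large residue characteristic they remain nonzero, and they control $|F_K|^s$ for every $s$. Take $D=D(n,d,\eta)$ from Theorem \ref{testing}(2).

For $q\ge4$, a box is adapted to $g$ exactly when $|g_i(\varphi(h))-g_i(\varphi(0))|<|g_i(\varphi(0))|$ for all $i$ and all $h\in U^n$. So the adapted boxes form a definable subset of the affine space of polynomial maps of degree at most $D$. For each $(s',c')\in[0,1]^{1+m}$ with coordinates in $\frac1L\ZZ$, the function
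\[
\varphi\longmapsto F(\varphi(0))^{Ls'}\,J(\varphi)^L\prod_jJ(\varphi_j)^{-Lc'_j},
\]
extended by zero outside this subset, is a constructible motivic function. Its specialization to $K$ is locally bounded if and only if $|F_K|^{s'}$ passes the test $(c',D)$.

Choose $M$ so large that local boundedness transfers for each of these finitely many functions, and so that both parts of Theorem \ref{testing} apply with $D$ and $\eta$.

Now let $(s,c)\in\cT(|F_K|)$. Obtain $(s',c')$ from $(s,(1-\eta)c)$ by rounding each coordinate down to $\frac1L\ZZ$. The kernel $|F_K|^{s'}$ is of type $c'/(1-\eta)$, since this vector is at most $c$. By Theorem \ref{testing}(1) it passes the test $(c',D)$. Hence so does $|F_{K'}|^{s'}$. By Theorem \ref{testing}(2),
\[
(1-\eta)(s',c')\in\cT(|F_{K'}|).
\]
This point lies within $3\eta\le\eps$ of $(s,c)$. Exchanging $K$ and $K'$ finishes the proof.
\end{proof}

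For the remaining theorems we compare the test with arcs. We use the following form of Hironaka's theorem \cite{Hi}. Given finitely many nonzero ideals on an affine space $Y$ in characteristic zero, there is a proper morphism $Z\to Y$ with $Z$ smooth that is an isomorphism away from their zero loci, and such that each ideal pulls back to the ideal of a divisor supported on one fixed simple normal crossings divisor $\bigcup E_i$.

\begin{lem}\label{arcs}
Let $W$ be an algebraic kernel over a local field $K$.
\begin{enumerate}
\item Let $\varphi$ be an arc of boxes over $K$ of degree at most $D$ in $h$. If $W_K^s$ passes the test $(c,D)$, then $\lambda_\varphi(s,c)\ge0$.
\item If $K$ has characteristic zero and $(s,c)\in\cT^{\rm arc}_K$, then $W_K^s$ passes the test $(c,D)$ for every $D$.
\item If $W$ has coefficients in $\ZZ$, then for each $D$ there is $M$ such that $W_K^s$ passes the test $(c,D)$ for all $(s,c)\in\cT^{\rm arc}_{\overline\QQ}$ and all $K$ of characteristic larger than $M$.
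\end{enumerate}
\end{lem}

\begin{proof}
(1) The polynomials $\det d_h\varphi$ and $g_i\circ\varphi$ are nonzero. Choose $h_0\in K^n$ where none of their lowest coefficients in $\tau$ vanishes, and a small $\theta\in K^\times$. For all small $\tau\in K^\times$, the map $h\mapsto\varphi(\tau,h_0+\theta h)$ is an adapted box with bounded coefficients. For this box and the kernel $W_K^s$, the quantity \eqref{test} is comparable to $|\tau|^{\lambda_\varphi(s,c)}$. Now let $\tau\to0$.

(2) Let $Y$ be the affine space of polynomial maps $\varphi$ of degree at most $D$. For adapted boxes, $|a_l(\varphi(0))|$ is comparable to $\sup_{U^n}|a_l\circ\varphi|$, and hence to $\|a_l\circ\varphi\|$. So it suffices to bound
\[
R(\varphi)=J(\varphi)\prod_l\|a_l\circ\varphi\|^{se_l}\prod_jJ(\varphi_j)^{-c_j}
\]
on bounded sets of boxes.

Apply Hironaka's theorem to the ideals generated by the coefficients of $\det d\varphi$, of $a_l\circ\varphi$, and of $\Delta_j(\varphi)$. None of these ideals vanishes at a box, so every box lifts to $Z(K)$. Near a point of $Z(K)$, the function $R$ is comparable to $\prod|y_i|^{\mu_i}$. Here the $y_i$ are local equations of the components $E_i$ through that point, and $\mu_i$ is the corresponding linear combination of the multiplicities of the ideals along $E_i$.

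Each such $E_i$ has a $K$-point lying on no other component. Take a formal arc through that point, transversal to $E_i$, map it to $Y$, and truncate it at a high order in $\tau$. The result is an arc of boxes $\varphi$ over $K$ with $\lambda_\varphi(s,c)=\mu_i$. Hence $\mu_i\ge0$, and $R$ is locally bounded on $Z(K)$. Since $Z(K)\to Y(K)$ is proper, (2) follows.

(3) Take the resolution over $\QQ$. Every $E_i$ has a $\overline\QQ$-point lying on no other component, so all the $\mu_i$ are non-negative. The resolution does not depend on $(s,c)$. It extends, with the same properties and multiplicities, over $\ZZ[1/M!]$ for some $M$. The argument for (2) then bounds $R$ over every $K$ of characteristic larger than $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Let $(s,c)\in\cT(W_K)$. By Theorem \ref{testing}(1) and Lemma \ref{arcs}(1), $\lambda_\varphi(s,(1-\eps)c)\ge0$ for all arcs over $K$ and all $\eps$. So $(s,c)$ lies in the closed set $\cT^{\rm arc}_K$.

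Conversely, let $(s,c)\in\cT^{\rm arc}_K$. By Lemma \ref{arcs}(2) and Theorem \ref{testing}(2), $(1-\eps)(s,c)\in\cT(W_K)$ for all $0<\eps<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{arch}]
The arcs of a given degree, with given values of all the orders occurring in $\lambda_\varphi$, form a constructible set over $\QQ$. If this set has a point over some field of characteristic zero, it has one over $\overline\QQ$. Hence $\cT^{\rm arc}_{\overline\QQ}\subset\cT^{\rm arc}_K$ for every $K$ of characteristic zero, with equality for $K=\CC$. By Theorem \ref{criterion}, $\cT=\cT^{\rm arc}_{\overline\QQ}$, and (1) follows. Assertion (3) follows from Lemma \ref{arcs}(3) and Theorem \ref{testing}(2).

For (2) and (4), let $(s,c)\in[0,1]^{1+m}$ lie outside $\cT$. Choose an arc $\varphi$ over a number field $k$ with $\lambda_\varphi(s,c)<0$. The field $k$ embeds in a finite extension of $\QQ_{p_0}$. It also embeds in $\QQ_p$ for each of the infinitely many primes $p$ that split completely in $k$. By Theorem \ref{criterion}, $(s,c)$ lies outside the closed regions of all these fields. This proves (2).

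For all large primes $p$ that split completely in $k$, the arc reduces to an arc over $\FF_p\subset\FF_p\llp t\rrp$ with the same function $\lambda_\varphi$. Choose $\eps$ with $\lambda_\varphi(s,(1-\eps)c)<0$. When $p$ is large enough, Theorem \ref{testing}(1) and Lemma \ref{arcs}(1) give $\lambda_\varphi(s',(1-\eps)c')\ge0$ for all $(s',c')$ in $\cT(W_{\FF_p\llp t\rrp})$, and hence on its closure. So this closure does not contain $(s,c)$, which proves (4).
\end{proof}

\end{document}
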